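\documentclass[onefignum,onetabnum]{siamart190516}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newsiamremark{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{On triangulations of polynomial size for polyhedra\\ under the maximum angle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximum angle condition is the standard guarantee of accuracy for finite elements on thin simplices. Any polygonal geometry in the plane can be triangulated under this condition with polynomially many triangles, but no such result has been available for polyhedra. We prove that every family of convex polytopes in $\R^d$ with $n$ vertices has a conforming triangulation with at most $n^{C}$ simplices whose dihedral angles are all at most $\theta<\pi$. Here $C$ and $\theta$ depend only on $d$, so neither bound is affected by the lengths, gaps or angles of the input. Two applications are given: (1) a polyhedral mesh of bounded local complexity has such a refinement with a bounded number of simplices per element; (2) on this refinement, conforming elements of any order converge optimally, also for discontinuous coefficients, whatever the shapes of the polyhedra.
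\end{abstract}

\section{Introduction}

Finite element methods (FEMs) tolerate arbitrarily thin simplices under the \textit{maximum angle condition}, which asks that no dihedral angle of a simplex, or of one of its faces, approach $\pi$ \cite{BA,Jamet,KKV,Krizek}. Geometry, however, usually comes as polyhedra, such as a domain with material interfaces or a grid cut by fractures. These have short edges, sharp wedges and nearly touching faces. Virtual element methods (VEMs) \cite{VEM} keep the polyhedra as elements, and their analysis then relies on shape assumptions \cite{BS,CC}. Building on \cite{CWW}, Guo \cite{Guo,Guo2} imposed the maximum angle condition on a triangulation of the faces and obtained optimal estimates for three classes of elements. The reason for staying on the faces is that it is hard to triangulate the interiors conformingly under this condition, even for cubes cut by one plane \cite[Section 5]{Guo}.

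Behind this lies a basic question. Can every polyhedral geometry be triangulated under the maximum angle condition, at a cost that depends only on its number $n$ of vertices? In the plane the answer is yes. Polygons were treated in \cite{BDE,BMR}. For arbitrary planar straight line graphs, Mitchell \cite{Mitchell} obtained $O(n^2\log n)$ triangles with angles at most $157.5^\circ$, and Tan \cite{Tan} obtained $O(n^2)$ triangles with angles at most $132^\circ$. Bishop \cite{Bishop} reached $90^\circ$ with $O(n^{2.5})$ triangles.

Much less is known for $d\ge3$; see the survey \cite{BE} and the introductions of \cite{Bishop,Rand}. Bern, Chew, Eppstein and Ruppert \cite{BCER} constructed nonobtuse triangulations of polynomial size for point sets, where there are no faces to respect. Mitchell and Vavasis \cite{MV} mesh general polyhedra, but the number and the quality of their simplices depend on the geometry. To our knowledge, no bound in terms of $n$ alone was known for polyhedra, for any fixed angle below $\pi$. The obstacle is propagation. Two nearby faces must carry matching triangulations, so every new vertex or edge is passed on to further faces. In 3D the transported edges also cross and create new vertices.

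In this work, we answer the question in every dimension. We prove the following results, with constants $\theta_d<\pi$ and $C_d$ that depend only on $d$.
\begin{itemize}
\item[(1)] Any family of convex polytopes in $\R^d$ with $n\ge2$ vertices in total has a conforming triangulation $\cT$ with
\begin{equation}\label{main}
\#\cT\le n^{C_d}\qquad\text{and}\qquad\text{all dihedral angles}\le\theta_d
\end{equation}
(Theorem \ref{thm_main}). The polytopes may overlap and have any dimension. Thus nonconvex polyhedra, interfaces and fracture networks are included.
\item[(2)] For a mesh, $n$ can be replaced by the local number of vertices, and each element is then divided into at most $n^{C_d}$ simplices (Theorem \ref{thm_local}).
\item[(3)] The resulting conforming methods have optimal errors, with no assumption on element shapes (Theorem \ref{thm_fem}).
\end{itemize}
The constants from our proof are very large. We do not propose a practical mesh generator, and we do not reach $\theta_d=\pi/2$ in \eqref{main}.

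The proof is an induction on the dimension of the polytopes and has two main new ingredients. The first one stops the propagation. Unrelated triangulations on the two sides of a surface can be joined by a thin layer, provided the surface crosses all faces at a uniformly positive angle. We show that such surfaces exist in every arrangement, with an angle independent of the number of faces. The second one deals with extreme ratios of lengths. Every vertex we create is given by a formula of bounded length in the input data. Hence the triangulation of a moving cross-section needs to be changed only polynomially often, however many scales it passes through.

Several tools are adapted from elsewhere. Projection along a regular direction and Lipschitz fields tangent to all strata come from Lipschitz geometry \cite{Mostowski,Valette}, where the constants depend on the given set or family. The separation of scales resembles the quadtree shortcuts of \cite{BEG}, and following a triangulation between events is the idea of kinetic data structures \cite{BGH}. The correctors in Lemma \ref{lem_smooth} are modeled on the width functions of \cite{ACP}. We also use versions of Thurston's jiggling \cite{Thurston} and Whitehead's secant approximation \cite{Whitehead}.

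The remainder has five sections. Section \ref{sec:frame} states hypotheses on a cutting surface and shows that they allow triangulations to be glued. Section \ref{sec:cut} constructs such surfaces, and Section \ref{sec:main} proves \eqref{main}. The last two sections contain the applications. Two technical proofs are placed in the Appendix.

\section{A gluing framework}\label{sec:frame}

Let $d\ge2$. A \textit{polytope} is the convex hull of finitely many points of $\R^d$. A \textit{family} $\cP$ is a finite set of polytopes, always taken to include the faces of its members. Its union is $|\cP|$, and $\dim\cP$ is the largest dimension of a member. A \textit{triangulation of $\cP$} is a finite simplicial complex with union $|\cP|$ in which every member of $\cP$ is a subcomplex. A nonconvex polyhedron fits this setting, since it is a union of polynomially many cells of the arrangement of its facet hyperplanes.

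We write $B(a,r)$ for an open ball, $\lambda_v$ for barycentric coordinates and $I$ for piecewise linear nodal interpolation. The \textit{carrier} of a point is the smallest simplex containing it. Until Section \ref{sec:fem}, the generic constant $C$ and the constants hidden in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $d$.

\subsection{Ordered triangulations}
For nonzero vectors $e_1,\dots,e_j$, let $\kappa\in[1,\infty]$ be the least number such that
\begin{equation}\label{kappa}
\sum_i|a_i|\,|e_i|\le\kappa\,\Big|\sum_i a_ie_i\Big|\qquad\forall a\in\R^j .
\end{equation}
It depends only on the directions of the vectors. A triangulation is \textit{ordered} if its vertices are totally ordered. A simplex $\sigma$ with vertices $v_0<\dots<v_j$ has the \textit{path edges} $e_i=v_i-v_{i-1}$, and $\kappa(\sigma)$ is their constant in \eqref{kappa}. We put $\kappa(\cT)=\max_{\sigma\in\cT}\kappa(\sigma)$. By \eqref{kappa}, every unit vector $\xi$ parallel to $\sigma$ satisfies
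\begin{equation}\label{jamet}
\max_i|\xi\cdot e_i|/|e_i|\ge1/\kappa(\sigma).
\end{equation}

\begin{lemma}\label{lem_kappa}
The following properties hold.
\begin{itemize}
\item[(\textbf{G1})] $\kappa(\sigma')\le\kappa(\sigma)$ for every face $\sigma'$ of $\sigma$.
\item[(\textbf{G2})] $\Lip(Iw)\le\kappa(\sigma)\Lip(w)$ for every scalar or vector function $w$ on the vertices of $\sigma$.
\item[(\textbf{G3})] All dihedral angles of $\sigma$ are at most $\pi-\arcsin(1/\kappa(\sigma))$.
\item[(\textbf{G4})] The constant in \eqref{kappa} at most doubles if each unit direction changes by at most $1/(2\kappa)$. It grows by a bounded factor under a linear map with $|A\xi|\simeq|\xi|$ on the span, and when one appends a vector whose angle with the span is $\gtrsim1$.
\end{itemize}
\end{lemma}
\begin{proof}
The path edges of a face are sums of disjoint groups of the $e_i$, which gives (G1). The derivative of $Iw$ along $\sum a_ie_i$ is $\sum a_i(w(v_i)-w(v_{i-1}))$, which gives (G2). Property (G4) follows from the triangle inequality.

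For (G3), let $\nu_v=\nabla\lambda_v/|\nabla\lambda_v|$. The dihedral angles are $\pi-\angle(\nu_v,\nu_{v'})$ with $v\ne v'$. By \eqref{jamet}, some unit edge vector $t$ has $t\cdot\nu_v\ge1/\kappa(\sigma)$. Since $\lambda_v$ increases along it, $t$ points toward $v$. Hence $t\cdot\nu_{v'}\le0$, and $\angle(\nu_v,\nu_{v'})\ge\arcsin(1/\kappa(\sigma))$.
\end{proof}

The next two lemmas produce new triangulations from old ones.

\begin{lemma}\label{lem_constr}
Let $\cT$ be an ordered triangulation.
\begin{itemize}
\item[(a)] For every integer $m\ge1$, $\cT$ has an ordered subdivision with $\kappa\le\kappa(\cT)$ in which the pieces of $\sigma$ have diameter at most $(d/m)\diam\sigma$. The barycentric coordinates of its vertices are multiples of $1/m$.
\item[(b)] Let $W$ be a finite set of affine functions with $|\nabla w|\le s$, any two of which satisfy $w\le w'$ or $w\ge w'$ on each simplex. Then the region over $|\cT|$ between $\min W$ and $\max W$ has an ordered \emph{staircase triangulation} with vertices $(v,w(v))$ and $\kappa\le(1+2s)\kappa(\cT)+1$. The graphs and the parts over the simplices of $\cT$ are subcomplexes.
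\item[(c)] Let $\cT'$ be any ordered subdivision of $\cT$. Then $|\cT|\times[0,L]$ has a triangulation, combinatorially independent of $L$, that equals $\cT$ at the bottom and $\cT'$ at the top and has no other vertices. Each $\sigma\times[0,L]$ is a subcomplex. If the bottom vertices precede the top ones and $\diam\sigma\lesssim L$, its simplices have $\kappa\lesssim\kappa(\cT)\kappa(\cT')$.
\end{itemize}
\end{lemma}
\begin{proof}
See Appendix \ref{app:constr}.
\end{proof}

\begin{lemma}[Straightening]\label{lem_straight}
Let $\cT$ be a finite simplicial complex and $\Psi:|\cT|\to|\cP|$ a homeomorphism such that every member of $\cP$ is the image of a subcomplex. Suppose that $(1-\mu)\Psi+\mu I\Psi$ is injective on each simplex for $0\le\mu\le1$. Then $I\Psi$ maps $\cT$ isomorphically onto a triangulation of $\cP$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:straight}.
\end{proof}

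\begin{remark}\label{rem_straight}
Suppose $\kappa(\sigma)\lesssim1$, and suppose $\Lip(\Psi-A)$ is sufficiently small on $\sigma$ for an affine map with $|Ax-Ay|\simeq|x-y|$. By (G2), $\Lip(I\Psi-A)$ is small too. Then the injectivity condition holds on $\sigma$, and $\kappa(I\Psi(\sigma))\lesssim1$ by (G4).
\end{remark}

\subsection{Tame numbers}
Instead of counting vertices, we record how they are computed. Let $N$ be an integer and let $\cD\subset\R$ satisfy $\{1,\dots,N\}\subset\cD$ and $\#\cD\le2N$. This set holds the input data. We always assume that $N$ exceeds a constant depending only on $d$.

A number is \textit{tame} if it equals $\varphi(s)$, where $s$ is a tuple of elements of $\cD$ and $\varphi$ belongs to a finite list of everywhere defined semialgebraic functions. The list depends only on $d$. Like the constant $C$, it is enlarged a bounded number of times during a proof, and it never depends on $N$ or $\cD$.

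Points, hyperplanes and affine functions are tame if their coefficients are. Polytopes and triangulations are tame if their vertices are. A vector field $\tau$ is tame if each value $\tau(x)$ has the form $\varphi(x,s)$, where the choice of $\varphi$ and $s$ may vary with $x$. We use three immediate facts.
\begin{itemize}
\item There are at most $N^C$ tame numbers, so a tame triangulation has at most $N^C$ simplices.
\item Integers of size at most $N^C$ are tame. So is the result of a fixed semialgebraic operation on boundedly many tame numbers.
\item A polytope is tame if and only if it is an intersection of half-spaces bounded by tame hyperplanes. Indeed, each vertex is determined by $d$ of the hyperplanes, and each hyperplane needed can be computed from at most $d$ vertices.
\end{itemize}

A triangulation is \textit{good} if it is ordered and tame and has $\kappa\lesssim1$. We shall prove the following statement by induction on $k$.
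\begin{itemize}
\item[($\mathbf{S}_k$)] Every family with $\dim\cP\le k$ and vertex coordinates in $\cD$ has a good triangulation.
\end{itemize}
We denote its bound on $\kappa$ by $\kappa_k$. Once $(\mathrm S_k)$ is known, it applies to every tame family with the same $\kappa_k$. For this, replace $N$ by a power $N'$, and $\cD$ by the vertex coordinates together with $1,\dots,N'$.

\subsection{General hypotheses}
A \textit{cut} for $\cP$ is a pair of a continuous function $g$ and a vector field $\tau$ on $\R^d$ satisfying the hypotheses below, where $\Gamma=\{g=0\}$.
\begin{itemize}
\item[\textbf{(H1)}] (Piecewise linearity) A neighborhood of $\Gamma$ is covered by finitely many $d$-polytopes, called cells, on each of which $g$ is affine.
\item[\textbf{(H2)}] (Invariance) $\tau$ is tame, $\Lip\tau\le1/N$, and $\Phi_s(x)=x+s\tau(x)$ maps each member of $\cP$ onto itself for $0\le s\le1$.
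\item[\textbf{(H3)}] (Transversality) $\nabla g\cdot\tau(x)\gtrsim|\nabla g|\,|\tau(x)|>0$ for each $x\in\Gamma$ and each cell containing $x$.
\item[\textbf{(H4)}] (Thickness) Each connected component $\Gamma'$ of $\Gamma$ has $\diam\Gamma'\le N^C\min_{\Gamma'}|\tau|$.
\end{itemize}
Note that a power of $N$ may be lost in (H4), but not in (H3).

We verify (H2) as follows. A set $\cH$ of hyperplanes \textit{defines} $\cP$ if each member is an intersection of closed half-spaces bounded by hyperplanes of $\cH$. A field $\tau$ is \textit{tangent} to $\cH$ if $\tau(x)$ is parallel to $H$ whenever $x\in H\in\cH$. If $\ell_H$ is the signed distance to $H$, tangency gives $|\nabla\ell_H\cdot\tau(x)|\le\Lip(\tau)|\ell_H(x)|$. Hence
\begin{equation}\label{sign}
\operatorname{sign}\ell_H(x+s\tau(x))=\operatorname{sign}\ell_H(x)\qquad\text{if }|s|\Lip\tau<1 .
\end{equation}
In this range $\Phi_s$ is a homeomorphism of $\R^d$, so it maps every polytope defined by $\cH$ onto itself.

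\begin{theorem}[Gluing]\label{thm_glue}
Assume $(\mathrm S_{k-1})$. Let $\dim\cP\le k$ and $X=|\cP|$, and let $(g,\tau)$ be a cut for $\cP$. Suppose the sets $X^\pm=X\cap\{\pm g\ge0\}$ have good triangulations $\cT^\pm$ in which $P\cap X^\pm$ and $P\cap\Gamma$ are subcomplexes for all $P\in\cP$. Then $\cP$ has a good triangulation.
\end{theorem}
\begin{proof}
\textit{Step 1. (Opening a layer)} Let $Y=X\cap\Gamma$. Form a space $Z$ from disjoint copies of $X^-$, $Y\times[0,1]$ and $X^+$ by attaching $Y\times\{0\}$ to $X^-$ and $Y\times\{1\}$ to $X^+$. Define $\Psi:Z\to X$ as the identity on $X^-$, as $\Phi_s(x)$ at $(x,s)\in Y\times[0,1]$, and as $\Phi_1$ on $X^+$.

Given $y\in X$, put $x(s)=\Phi_s^{-1}(y)\in X$. By (H2),
\[
x(s')-x(s)=-(s'-s)\big(\tau(x(s))+O(|\tau(x(s))|/N)\big).
\]
By (H1) and (H3), the function $g(x(s))$ therefore passes from positive to negative values at each of its zeros. So exactly one of three cases occurs: $g(x(0))<0$; there is a zero in $[0,1]$, and it is unique; or $g(x(1))>0$. Thus $\Psi$ is a continuous bijection of compact spaces, hence a homeomorphism. In particular $\dim Y\le k-1$. Also, $\Psi^{-1}(P)$ consists of $P\cap X^-$, $(P\cap\Gamma)\times[0,1]$ and $P\cap X^+$.

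\textit{Step 2. (Filling the layer)} By (H4) and Lemma \ref{lem_constr}(a) with $m=N^C$, we may assume $\diam\sigma\le\min_\sigma|\tau|$ for all simplices $\sigma\subset Y$ of $\cT^\pm$. Apply $(\mathrm S_{k-1})$ to the family of all these simplices. This gives a good triangulation $\cT'$ of $Y$ that refines both traces.

Place $\cT'$ on $Y\times\{1/2\}$ and fill the two halves of the layer by Lemma \ref{lem_constr}(c), each with $\cT'$ as its top. Order the vertices of $\cT^-$ first, then those of $\cT^+$, then those of $\cT'$. We obtain a triangulation of $Z$ in which each $\Psi^{-1}(P)$ is a subcomplex.

\textit{Step 3. (Straightening)} On the simplices of $\cT^\pm$, Remark \ref{rem_straight} applies with $A$ the identity. Now let $\sigma\subset Y$ be a simplex of $\cT^\pm$. Some cell contains a relatively open part of $\sigma$. Choose $x_\sigma$ in that part and put $L=|\tau(x_\sigma)|$. By (H3), the angle between $\tau(x_\sigma)$ and $\sigma$ is $\gtrsim1$.

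Measure lengths on $\sigma\times[0,1]$ with the last coordinate multiplied by $L$. Then the simplices over $\sigma$ in the corresponding half of the layer have $\kappa\lesssim1$. The affine map $A(x,s)=x+s\tau(x_\sigma)$ preserves lengths up to a bounded factor. The difference $\Psi-A=s(\tau(x)-\tau(x_\sigma))$ has Lipschitz constant at most $2/N$.

So Lemma \ref{lem_straight} and Remark \ref{rem_straight} give a triangulation of $\cP$ with $\kappa\lesssim1$. Its vertices are $v+s\tau(v)$ with $v$ tame and $s\in\{0,\frac12,1\}$, and so they are tame.
\end{proof}

\section{The cutting surfaces}\label{sec:cut}

In this section, we construct a cut around any tame ball. We begin with a triangulation whose quality deteriorates polynomially with the number of hyperplanes. It will serve only to define vector fields and coordinates.

\subsection{A preliminary triangulation}
\begin{lemma}\label{lem_weak}
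Let $K$ be a $d$-polytope defined by a set $\cH$ of $q$ tame hyperplanes, some of which may cross $K$. Then $K$ has a tame ordered triangulation with $\kappa\le q^C$ in which every simplex lies in a closed half-space of every $H\in\cH$.
\end{lemma}
\begin{proof}
We use induction on the dimension, the case of an interval being clear. The unit vectors within angle $\alpha$ of a hyperplane fill a fraction $O(\alpha)$ of the sphere. So some direction makes an angle $\gtrsim1/q$ with every $H$, and after rounding it is tame. Take it as the vertical direction.

Each $H$ is then the graph of an affine function $w_H$ with $|\nabla w_H|\lesssim q$. The projection of $K$ is given by inequalities $w_H\le w_{H'}$. Triangulate it by induction, using the at most $q^2$ hyperplanes $\{w_H=w_{H'}\}$. Then apply Lemma \ref{lem_constr}(b) and keep the simplices in $K$.
\end{proof}

Let $\Lambda$ be a power of $N$ that bounds $\kappa$ for this triangulation. Since $K$ is convex, (G2) gives
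\begin{equation}\label{lipI}
\Lip(Iw)\le\Lambda\Lip(w)\quad\text{on }K
\end{equation}
for every function $w$ on the vertices. Moreover, if $x\in H\cap K$, then the carrier of $x$ lies in $H$. So a field supported in $K$ is tangent to $\cH$ if its value at each point is parallel to the carrier of that point.

\subsection{A smooth cut}
Let $K=[-3,3]^d$ be triangulated by Lemma \ref{lem_weak}. Define the symmetric matrix
\[
M(x)=\sum_v\lambda_v(x)(v-x)(v-x)^T=I(xx^T)-xx^T .
\]
Then $|M|\lesssim1$, and $\Lip M\lesssim\Lambda$ by \eqref{lipI}. The range of $M(x)$ is parallel to the carrier $F$ of $x$. Conversely, if $\dist(x,\partial F)\ge\theta$, then
\begin{equation}\label{Minv}
\text{each unit vector $\xi$ parallel to $F$ equals $M(x)\zeta$ for some $|\zeta|\le\theta^{-2}$.}
\end{equation}
Indeed, $x\pm\theta\xi\in F$ gives $|\partial_\xi\lambda_v|\le\lambda_v(x)/\theta$. By the Cauchy--Schwarz inequality,
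\[
1=\sum_v\partial_\xi\lambda_v\;\xi\cdot(v-x)\le\theta^{-1}(\xi\cdot M(x)\xi)^{1/2}.
\]

To measure how well a vector $p$ can be followed by a tangent field, we put
\[
\gamma(x,p)=\max_{|\zeta|\le1}\Big(p\cdot M(x)\zeta-\tfrac12|p|\,|M(x)\zeta|\Big)\ge0 .
\]
Write $p=p_F+p_\perp$ with $p_F$ parallel and $p_\perp$ orthogonal to $F$. The definition and \eqref{Minv} give
\begin{subequations}
\begin{align}
&|\gamma(x,p)-\gamma(x',p')|\lesssim|p-p'|+\Lambda|p|\,|x-x'|,\label{gam1}\\
&\gamma(x,p_F+\mu p_\perp)\ge\gamma(x,p)\quad\text{for }0\le\mu\le1,\label{gam2}\\
&\gamma(x,p_F)\ge\tfrac12\theta^2|p_F|\quad\text{if }\dist(x,\partial F)\ge\theta.\label{gam3}
\end{align}
\end{subequations}

\begin{lemma}\label{lem_smooth}
There is a smooth function $g$ on $K$ such that $\|g\|_{C^2}\le N^C$, $\big|g(x)-(|x|^2-2)\big|\le\frac12$, and
\[
|g(x)|+\gamma(x,\nabla g(x))\ge N^{-C}\qquad\forall x\in K .
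\]
\end{lemma}
\begin{proof}
Let $Z_j$ be the union of the simplices of dimension at most $j$, with $Z_{-1}=\emptyset$. Starting from $g=|x|^2-2$, we achieve the last inequality on $Z_0,\dots,Z_d$ in turn. Each stage changes the values of $g$ by $O(1/N)$.

At stage $j$, let $B\ge N$ be a power of $N$ that bounds $\Lambda$, the number of simplices and $\|g\|_{C^2}$, and for which $|g|+\gamma\ge1/B$ on $Z_{j-1}$.

\textit{Step 1. (A small tangential gradient)} Let $\epsilon=B^{-3d-5}$. We add to $g$ an affine function with coefficients in $[0,B^{-2}]^{d+1}$ so that
\begin{equation}\label{sard}
|g|+|(\nabla g)_F|\ge\epsilon\quad\text{on every $j$-simplex }F.
\end{equation}
To see that this is possible, take an $\epsilon$-net of $O(\epsilon^{-j})$ points in each $F$. If \eqref{sard} fails, its left side is $O(B\epsilon)$ at a net point. For one net point, this happens for a set of coefficients of measure $O((B\epsilon)^{j+1})$. The total excluded measure is $O(B^{j+2}\epsilon)$, which is less than $B^{-2(d+1)}$.

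This completes stage $0$. For $j\ge1$, \eqref{gam1} shows that $|g|+\gamma\ge1/(2B)$ within distance $\theta=B^{-4}$ of $Z_{j-1}$.

\textit{Step 2. (Removing the normal gradient)} Let $\varrho\le\theta/4$. Take a smooth partition of unity $\{\chi_a\}$ subordinate to balls $U_a$ of radius $\varrho$ with bounded overlap, with $|D^i\chi_a|\lesssim\varrho^{-i}$ for $i\le2$. Keep only the indices for which $U_a$ contains a point $x_a\in Z_j$ with $\dist(x_a,Z_{j-1})\ge\theta$. Put $b_a=(\nabla g(x_a))_\perp$.

Any $x\in Z_j\cap U_a$ has distance at least $\theta/2$ from $Z_{j-1}$. By \eqref{Minv} and $\Lip M\lesssim B$, a unit vector parallel to the carrier of $x$ is within $O(B\varrho\theta^{-2})$ of a vector parallel to the carrier of $x_a$, and conversely. Hence
\[
|b_a-(\nabla g(x))_\perp|\lesssim\eta:=B^2\varrho\theta^{-2}\qquad\forall x\in Z_j\cap U_a .
\]
In particular, $b_a\cdot x$ varies by $O(\eta\varrho)$ on $F\cap U_a$ for each $j$-simplex $F$. So its values on $Z_j\cap U_a$ lie in at most $B$ intervals of length $O(\eta\varrho)$. Choose a smooth $\omega_a:\R\to\R$ with $\omega_a'=1$ on these intervals and
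\[
0\le\omega_a'\le1,\qquad|\omega_a|\lesssim B\eta\varrho,\qquad|\omega_a''|\lesssim(\eta\varrho)^{-1}.
\]
Let $\tilde g=g-\sum_a\chi_a(x)\,\omega_a(b_a\cdot x)$ and $\chi=\sum_a\chi_a\in[0,1]$. Then $|\tilde g-g|\lesssim B\eta\varrho$, and
\[
\nabla\tilde g=(\nabla g)_F+(1-\chi)(\nabla g)_\perp+O(B\eta)\quad\text{on }Z_j .
\]
Within distance $\theta$ of $Z_{j-1}$, \eqref{gam1} and \eqref{gam2} give $|\tilde g|+\gamma(x,\nabla\tilde g)\ge1/(2B)-O(B\eta)$. At the other points of $Z_j$ we have $\chi=1$. There \eqref{gam3} and \eqref{sard} give the lower bound $\theta^2\epsilon/2-O(B\eta)$.

Choose $\varrho$ as a negative power of $N$ with $B\eta\le\theta^2\epsilon/N$. Then $\|\tilde g\|_{C^2}\le N^C$, and $\tilde g$ completes stage $j$.
\end{proof}

\subsection{A piecewise linear cut}
A hyperplane with unit normal $\nu$ is called \textit{transversal} to a unit vector $e$ if $|\nu\cdot e|\gtrsim1$. Boundedly many hyperplanes can be made transversal to boundedly many vectors by one rotation, since a random rotation succeeds with positive probability. The rotation can be taken from a fixed finite net in $SO(d)$, and so it is tame.

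\begin{lemma}\label{lem_cut}
Let $\cP$ be a tame family, let $a\in\R^d$ and $r>0$ be tame, and let $E$ be a set of boundedly many unit vectors. There is a cut $(g,\tau)$ for $\cP$ with the following properties.
\begin{itemize}
\item[(i)] $g<0$ on $B(a,r)$, $g>0$ outside $B(a,2r)$, and $\tau=0$ outside $B(a,3r)$.
\item[(ii)] For a polytope $Q\subset B(a,7dr)$, each set $Q\cap\{\pm g\ge0\}$ is a union of pieces, each of which is the intersection of $Q$ with half-spaces bounded by tame hyperplanes transversal to all $e\in E$. For either sign, $Q\cap\Gamma$ is a union of faces of these pieces.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $a=0$ and $r=1$. Let $\cH$ consist of tame hyperplanes defining $\cP$ and $K=[-3,3]^d$. Let $g_0$ be the function of Lemma \ref{lem_smooth}. Choose a power $B\ge N$ of $N$ that bounds $\|g_0\|_{C^2}$ and $\Lip M$, and for which $|g_0|+\gamma\ge2/B$. On the set $U=\{|g_0|\le1/B\}\subset B(0,2)$ we have $\gamma\ge1/B$, and so $|\nabla g_0|\gtrsim1/B$.

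Let $\ell=B^{-4}$. Take the grid of simplices cut out by the hyperplanes $x_i\in\ell\mathbb Z$ and $x_i-x_j\in\ell\mathbb Z$. Rotate it so that these hyperplanes are transversal to all $e\in E$.

\textit{Step 1. (The field)} At each grid vertex $v\in U$, take a maximizer $\zeta$ in the definition of $\gamma(v,\nabla g_0(v))$ and round its entries to multiples of $\ell$. Take $\zeta=0$ at the other vertices, and interpolate linearly. The maximized expression is concave in $\zeta$. Hence, wherever $|g_0|\le1/(2B)$,
\[
\nabla g_0\cdot M\zeta-\tfrac12|\nabla g_0|\,|M\zeta|\ge1/B-O(B^2\ell)\ge1/(2B),
\]
and in particular $|M\zeta|\ge B^{-3}$ there. Define
\[
\tau_0=\min\{1,(3-|x|)_+\}\,\frac{M\zeta}{\max\{|M\zeta|,B^{-3}\}},
\]
extended by zero. This field is tame and tangent to $\cH$, and $\Lip\tau_0\le N^C$. Moreover,
\begin{equation}\label{half}
|\tau_0|=1\quad\text{and}\quad\nabla g_0\cdot\tau_0\ge\tfrac12|\nabla g_0|\qquad\text{where }|g_0|\le1/(2B).
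\end{equation}
By \eqref{sign}, $\tau=N^{-C}\tau_0$ satisfies (H2) for a suitable $C$.

\textit{Step 2. (The function)} Let $s_v\in[-c_1,c_1]$ be parameters, where $c_1$ is a small constant. At grid vertices with $|v|<5/2$, let $g(v)$ be $g_0(v)+\ell|\nabla g_0(v)|s_v$ rounded to a multiple of $\ell^2$. At the others let $g(v)=1$. Interpolate linearly.

Then (H1) and (i) hold, and $|g-g_0|\lesssim B\ell$ on $B(0,2)$. So \eqref{half} holds on $\Gamma$, which gives (H4). Each grid simplex meeting $\Gamma$ lies in $U$. For $x$ in a grid simplex $\Delta\subset U$,
\begin{equation}\label{gradg}
\frac{\nabla g|_\Delta}{|\nabla g_0(x)|}=\frac{\nabla g_0(x)}{|\nabla g_0(x)|}+\sum_{v\in\Delta}s_v\,\ell\nabla\lambda_v+O(B^2\ell).
\end{equation}
For small $c_1$, the last two terms together have length at most $1/10$. Then \eqref{half} gives (H3).

\textit{Step 3. (Transversality to $E$)} Choose the $s_v$ independently and uniformly. For $\Delta\subset U$ with barycenter $x$, and for $e\in E$, consider the event
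\[
\Big|\frac{\nabla g_0(x)\cdot e}{|\nabla g_0(x)|}+\sum_{v\in\Delta}s_v\,\ell\nabla\lambda_v\cdot e\Big|\le c_2 .
\]
At least one coefficient $|\ell\nabla\lambda_v\cdot e|$ is $\gtrsim1$, so the event has probability $O(c_2/c_1)$. It shares variables with boundedly many of the other events.

The local lemma \cite{EL} states that finitely many events of probability at most $p$, each independent of the collection of all but $D\ge1$ others, can all be avoided if $4pD\le1$. So for a small constant $c_2$, some choice of the $s_v$ avoids them all. By \eqref{gradg}, the zero hyperplane of $g|_\Delta$ is then transversal to all $e\in E$ whenever $\Delta$ meets $\Gamma$. The pieces $Q\cap\Delta\cap\{\pm g\ge0\}$ give (ii).
\end{proof}

\section{Triangulations of polynomial size}\label{sec:main}

Statement $(\mathrm S_0)$ is trivial. In this section we assume $(\mathrm S_{k-1})$ and fix a family $\cP$ as in $(\mathrm S_k)$, with $X=|\cP|$ not a single point. Let $\cH$ be a set of tame hyperplanes defining $\cP$. We first triangulate two types of pieces, and then cut $X$ into such pieces.

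\subsection{Shells}
Let $\|\cdot\|$ be the maximum norm. For $c\in\R^d$ put
\[
\Gamma_c(t)=\{x:\|x-c\|=t\},\qquad A_c(t_0,t_1)=\{x:t_0\le\|x-c\|\le t_1\}.
\]
The next lemma places no upper bound on $t_1/t_0$.

\begin{lemma}\label{lem_shell}
For each tame point $c$ there is a set of positive tame numbers, called critical, with the following property. Let $t_0\ge0$ and $t_1>2t_0$ be tame, and let $[t_0,t_1]$ contain no critical number. Then $X\cap A_c(t_0,t_1)$ has a good triangulation in which $P\cap A_c(t_0,t_1)$, $P\cap\Gamma_c(t_0)$ and $P\cap\Gamma_c(t_1)$ are subcomplexes for all $P\in\cP$.
\end{lemma}
\begin{proof}
Let $\cP(t)$ consist of the intersections of members of $\cP$ with the faces of $\Gamma_c(t)$. We first declare critical the nonzero numbers $|v_i-c_i|$, for the vertices $v$ of $\cP$, and the nonzero $\|\cdot\|$-distances from $c$ to members of $\cP$. The latter are tame, since each is the distance to a simplex spanned by vertices. For all other $t>0$ we have $\dim\cP(t)\le k-1$.

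If $t_0=0$, every member of $\cP$ that meets $A_c(0,t_1)$ contains $c$. This includes all faces, so a nonempty $P\cap A_c(0,t_1)$ is the cone from $c$ over $P\cap\Gamma_c(t_1)$. Take the cone over a good triangulation of $\cP(t_1)$, with $c$ as the first vertex. It is good by (G4). From now on let $t_0>0$.

\textit{Step 1. (Candidate vertices)} Each vertex of $\cP(t)$ is the intersection of $d$ hyperplanes, taken from $\cH$ and from $x_i-c_i=\pm t$. Apply $(\mathrm S_{k-1})$ to the data set formed by the coordinates of these vertices and $1,\dots,N'$, with $N'=N^C$ independent of $t$.

It follows that there are at most $N^C$ curves $w_i(t)=\psi(t,s)$ with the following property. Here $\psi$ ranges over a fixed finite list of semialgebraic maps, and $s$ over tuples in $\cD$. For each noncritical $t$, the points $w_i(t)$ include the corners of $\Gamma_c(t)$, the vertices of $\cP(t)$, and the vertices of some ordered triangulation of $\cP(t)$ with $\kappa\le\kappa_{k-1}$.

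\textit{Step 2. (Events)} Fix a finite semialgebraic partition of the unit sphere into sets of diameter at most $1/(2\kappa_{k-1})$. Record the following information as a function of $t$:
\begin{itemize}
\item the orientation, in $\{0,\pm1\}$, of each $(d+1)$-tuple of the $w_i$;
\item the sign of each $w_i$ with respect to each hyperplane of $\cH$ and each $x_l-c_l=\pm t$;
\item whether $w_i=w_j$, and if not, the set containing the direction of $w_i-w_j$;
\item whether $w_i$ is continuous at $t$.
\end{itemize}
Each item is a semialgebraic condition on $(t,s)$ from a fixed finite list. By cylindrical decomposition \cite[Section 2.3]{BCR}, for fixed $s$ it changes at boundedly many $t$, and these are semialgebraic functions of $s$. We declare all such positive $t$ critical.

On $[t_0,t_1]$ the curves are now continuous and the record is constant. Each member of $\cP(t)$ is the convex hull of the $w_i(t)$ for a fixed set of indices. The orientations of a labeled point configuration determine which sets of simplices form a complex, and which triangulate the convex hull of a given subset \cite[Section 4.1]{DRS}. So the triangulation $\cT$ from Step 1 at $t_0$ moves with its vertices through triangulations of $\cP(t)$. This motion is a homeomorphism
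\[
\Psi:|\cT|\times[t_0,t_1]\to X\cap A_c(t_0,t_1).
\]

\textit{Step 3. (Straightening)} The shell is a union of $2d$ convex frusta, on each of which $\|x-c\|$ is affine. Give $|\cT|\times[t_0,t_1]$ the staircase triangulation. The intersections of members of $\cP$ with faces of the frusta form a family, and each is the image of a subcomplex.

Consider a staircase simplex over $\sigma\in\cT$, and let $e_i(t)$ be the moving path edges of $\sigma$. Both $\Psi$ and $I\Psi$ map it into one frustum, and both send level $t$ into $\Gamma_c(t)$. On this level both maps are affine. The first sends the $i$th path edge of $\sigma$ to $e_i(t)$, and the second sends it to $e_i(t_0)$ or $e_i(t_1)$. Any convex combination of these vectors has a direction within $1/(2\kappa_{k-1})$ of that of $e_i(t_0)$. By (G4), every convex combination of the two maps is therefore injective. So Lemma \ref{lem_straight} applies.

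The path edges of the image simplex are vectors $e_i(t_0)$ or $e_i(t_1)$, all parallel to one facet of the cube, and one further edge. The latter has length $O(t_1)$, and its component normal to that facet is $t_1-t_0\ge t_1/2$. So $\kappa\lesssim1$ by (G4). The vertices $w_i(t_0)$ and $w_i(t_1)$ are tame.
\end{proof}

\subsection{Product pieces}
\begin{lemma}\label{lem_product}
There is an exponent $C_0$, determined by the bound $\#\cH\le N^C$, with the following property. Let $a$ and $r>0$ be tame. Let $\tau$ be a tame field tangent to $\cH$, with $e=\tau(a)$ a unit vector and $r\Lip\tau\le N^{-C_0}$. Let $\cQ$ be a family in $B(a,2r)$, each of whose members is the intersection of a member of $\cP$ with half-spaces bounded by tame hyperplanes transversal to $e$. Then $\cQ$ has a good triangulation.
\end{lemma}
\begin{proof}
Use tame orthonormal coordinates $(y,z)$ with origin $a$ and $z$-axis $e$. Let $Y=[-3r,3r]^{d-1}\times\{0\}$. Triangulate $Y$ by Lemma \ref{lem_weak} with the traces of $\cH$. Then give the box $Y\times[-3r,3r]$ the staircase triangulation. Its $\kappa$ is at most a power of $N$ determined by the bound on $\#\cH$.

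Let $\Psi$ be the nodal interpolant of $(y,z)\mapsto(y,0)+z\tau(y,0)$. Then $\Psi-\mathrm{id}$ interpolates $z(\tau(y,0)-e)$. By (G2), a large $C_0$ gives $\Lip(\Psi-\mathrm{id})\le1/N$ and $|\Psi-\mathrm{id}|\le r/N$. So $\Psi$ embeds the box, and by the contraction principle its image contains $B(a,2r)$.

Let $H\in\cH$. By \eqref{sign}, $\ell_H(\Psi(y,z))$ and $\ell_H(y,0)$ have the same sign at each vertex. On each simplex both are affine, and the second does not take both strict signs. So they have the same sign everywhere. Therefore
\begin{equation}\label{product}
\Psi^{-1}(P)=(P\cap Y)\times[-3r,3r]\qquad\forall P\in\cP,
\end{equation}
and in particular $\dim(P\cap Y)\le k-1$.

Now let $G$ be one of the transversal hyperplanes, and let $\Delta$ be a $d$-simplex of the box. The tame polytope $\Delta\cap\Psi^{-1}(G)$ lies in the graph of a tame affine function of $y$ with gradient $O(1)$. Let $W$ consist of all these functions and the constants $\pm3r$. Apply $(\mathrm S_{k-1})$ to the family formed by
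\begin{itemize}
\item the polytopes $P\cap Y$;
\item their intersections with the sets $\{w\le w'\}$, for $w,w'\in W$;
\item their intersections with the projections of the polytopes $\Delta\cap\Psi^{-1}(G)$.
\end{itemize}
Any two members of $W$ are comparable on each simplex of the resulting triangulation. By Lemma \ref{lem_constr}(b) and \eqref{product}, $\Psi^{-1}(X)$ has a good triangulation in which all $\Psi^{-1}(P)$ and $\Psi^{-1}(X\cap G)$ are subcomplexes.

Thus the relative interior of each simplex is mapped into $G$ or into one open side of $G$. It follows that $\Psi^{-1}(Q)$ is a subcomplex for every $Q\in\cQ$. Restrict to $\Psi^{-1}(|\cQ|)$, and apply Lemma \ref{lem_straight} and Remark \ref{rem_straight} with $A$ the identity.
\end{proof}

\subsection{The induction step}\label{sec:assembly}
\begin{lemma}\label{lem_step}
$(\mathrm S_{k-1})$ implies $(\mathrm S_k)$.
\end{lemma}
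\begin{proof}
Take a tame axis-parallel cube $K$, of side $\simeq\diam X$, that contains all points within distance $2\diam X$ of $X$. Triangulate it by Lemma \ref{lem_weak}, using $\cH$ and the facets of $K$. Let $V$ be the vertex set, which contains the vertices of $\cP$. Let $\Lambda$ be as in \eqref{lipI}, and put $\rho(x)=\min_{v\in V}\|x-v\|$.

For $f:V\to\R$ and any point $a$, the field
\begin{equation}\label{tauf}
\tau_f(y)=\sum_v\lambda_v(y)f(v)(v-y)=I\big(f(v)(v-a)\big)(y)-If(y)\,(y-a)
\end{equation}
is parallel to the carrier of $y$. After multiplication by a cutoff supported in $K$, it is tangent to $\cH$.

\textit{Step 1. (Separating the scales)} Consider the nonzero numbers $\|v-v'\|$ for $v,v'\in V$, and the critical numbers of all $c\in V$. Let $\delta_1<\dots<\delta_q$ be those not exceeding the side of $K$. Put $R=N\Lambda$.

Take the shells $A_c(0,\delta_1/R)$ for all $c\in V$. Next, if $\delta_{i+1}\ge5R^2\delta_i$, then $\|v-v'\|\le\delta_i$ is an equivalence relation on $V$. In that case take also $A_c(R\delta_i,\delta_{i+1}/R)$ for one $c$ in each class. Discard the shells that miss $X$. Lemma \ref{lem_shell} applies to all the remaining ones.

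The enlarged shells $A_c(t_0/2,2t_1)$ lie in $K$ and are pairwise disjoint. Indeed, for the same $i$ the centers are far apart, and for different $i$ the values of $\rho$ lie in disjoint ranges. We call the boundary components $\Gamma_c(t)$, $t>0$, of the shells \textit{rims}. For each rim,
\begin{equation}\label{gap}
\|v-c\|\le t/R\quad\text{or}\quad\|v-c\|\ge Rt\qquad\forall v\in V.
\end{equation}

Let $X_0$ be $X$ with the interiors of the shells removed. For $x\in X_0$ we have $\delta_1/R\le\rho(x)\le\delta_q$. If $3R\delta_i<\rho(x)<\delta_{i+1}/(3R)$ held, then $x$ would be interior to a shell. Hence
\begin{equation}\label{scale}
\text{for each $x\in X_0$, $\rho(x)$ is within a factor $3R$ of some $\delta_i$.}
\end{equation}

\textit{Step 2. (Cutting along the rims)} For a rim $\Gamma_c(t)$, let $f=0$ on the near vertices in \eqref{gap} and $f=1$ on the far ones. On $V$ we have $\Lip f\lesssim1/(Rt)$ and $\Lip(f(v)(v-c))\lesssim1$. Use \eqref{lipI} and \eqref{tauf} on the cube $\|y-c\|\le2t$. They give $If\lesssim1/N$, $\Lip\tau_f\lesssim\Lambda$, and
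\begin{equation}\label{radial}
\tau_f(y)=\sum_{v\text{ near}}\lambda_v(y)(y-v)=y-c+O(t/N).
\end{equation}
Multiply $\tau_f$ by a piecewise linear function of $\|y-c\|/t$ that equals $1$ on $[2/3,3/2]$ and vanishes outside $(1/2,2)$. Call the result $\tau_{c,t}$. These fields have disjoint supports.

Let $g$ be the minimum over all shells of $\max\{t_0-\|x-c\|,\|x-c\|-t_1\}$, where the first entry is omitted if $t_0=0$. Let $\tau=(N^2\Lambda)^{-1}\sum\pm\tau_{c,t}$, with the plus sign for outer rims. By \eqref{sign} and \eqref{radial}, $(g,\tau)$ is a cut for $\cP$. By Theorem \ref{thm_glue} and Lemma \ref{lem_shell}, it remains to find a good triangulation of $X_0$ in which the intersections of each $P$ with $X_0$ and with the rims are subcomplexes.

\textit{Step 3. (A cover of $X_0$)} Let $\epsilon\le1/N$ be a negative power of $N$, and put $r_x=\epsilon\rho(x)$. By \eqref{scale}, each $x\in X_0$ is within distance $r_x/10$ of a tame point of a lattice $v+(\epsilon\delta_i/NR)\mathbb Z^d$ with $v\in V$. From these tame points select a maximal set of \textit{centers} with $|a-b|\ge\max\{r_a,r_b\}/2$. The balls $B(a,r_a)$ cover $X_0$.

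Put $B_a^*=B(a,7dr_a)$, and call $a$ and $b$ \textit{neighbors} if $B_a^*$ meets $B_b^*$. Since $\rho$ is $1$-Lipschitz, neighbors satisfy $1/2\le r_a/r_b\le2$. So the number of neighbors of a center is bounded, independently of $\epsilon$. We can thus color the centers with $J\lesssim1$ colors so that distinct neighbors have different colors.

\textit{Step 4. (A direction at each center)} For each center $a$ we construct a tame field $\tau_a$ tangent to $\cH$, with $e_a=\tau_a(a)$ a unit vector and $\Lip\tau_a\lesssim\Lambda/\rho(a)$.

Suppose $B_a^*$ meets a rim $\Gamma_c(t)$. Then $\rho(a)\simeq t$, and $B_a^*$ meets no other rim. Take $\tau_a=\tau_{c,t}/|\tau_{c,t}(a)|$. By \eqref{radial}, each facet hyperplane of this rim that meets $B_a^*$ is transversal to $e_a$.

Otherwise, take $f(v)=(v-a)_l/|v-a|$ for a coordinate index $l$. On $V$ we have $\Lip f\lesssim1/\rho(a)$ and $\Lip(f(v)(v-a))\lesssim1$. So $\Lip\tau_f\lesssim\Lambda$ on $B(a,\rho(a))\subset K$. The $l$th component of $\tau_f(a)$ is
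\[
\sum_v\lambda_v(a)\,(v-a)_l^2/|v-a|,
\]
and the sum of these numbers over $l$ is at least $\rho(a)$. Hence $|\tau_f(a)|\ge\rho(a)/d$ for some $l$. For this $l$, take $\tau_a(y)=(1-|y-a|/\rho(a))_+\,\tau_f(y)/|\tau_f(a)|$.

We now fix $\epsilon$ so that $r_a\Lip\tau_a\le N^{-C_0}$ for all $a$, with $C_0$ from Lemma \ref{lem_product}.

\textit{Step 5. (Removing one color at a time)} Let $E_b$ be the set of the vectors $e_a$ over all neighbors $a$ of $b$, including $b$. Choose a tame cube $K_b$ with center $b$ and side $2r_b$ whose facets are transversal to all vectors of $E_b$. Note that
\begin{equation}\label{inside}
K_{b'}\subset B_b^*\quad\text{whenever $K_{b'}$ meets $B(b,3r_b)$.}
\end{equation}

If $K_b$ meets no rim, then $P\cap X_0\cap K_b=P\cap K_b$. Otherwise this set is a union of polytopes cut from $P\cap K_b$ by those facet hyperplanes of the rim that meet $K_b$. Let $\cQ_0$ be the family of all these polytopes. Then $|\cQ_0|=X_0$, and any good triangulation of $\cQ_0$ is as required in Step 2.

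For $j=1,\dots,J$, apply Lemma \ref{lem_cut} to $\cQ_{j-1}$, $b$, $r_b$ and $E_b$, for each center $b$ of color $j$. The resulting cuts $(g^b,\tau^b)$ act in disjoint balls, so $(\min_bg^b,\sum_b\tau^b)$ is a cut for $\cQ_{j-1}$. By \eqref{inside}, a member of $\cQ_{j-1}$ meets $B(b,2r_b)$ for at most one such $b$. If it does, we split it by Lemma \ref{lem_cut}(ii). Let $\cQ^b$ consist of the pieces in $\{g^b\le0\}$. Let $\cQ_j$ consist of the pieces on the other side and the members that were not split.

A member of $\cQ^a$ lies in the cube $K_{b'}$ from which it originated, and $K_{b'}\subset B_a^*$ by \eqref{inside}. It was cut from a member of $\cP$ by hyperplanes of three kinds:
\begin{itemize}
\item facet hyperplanes of $K_{b'}$;
\item facet hyperplanes of a rim, where both the rim and the hyperplane meet $K_{b'}$;
\item hyperplanes from Lemma \ref{lem_cut} at centers $b$ with $K_{b'}\subset B_b^*$.
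\end{itemize}
The centers $b'$ and $b$ here are neighbors of $a$. So all these hyperplanes are transversal to $e_a$, and $\cQ^a$ has a good triangulation by Lemma \ref{lem_product}.

Finally, $\cQ_J$ is empty, because the balls $B(b,r_b)$ cover $X_0$. The sets $|\cQ^b|$ of one color are disjoint. So Theorem \ref{thm_glue} gives good triangulations of $\cQ_{J-1},\dots,\cQ_0$ in turn. Since $J\lesssim1$, the constants and the list of semialgebraic functions are enlarged only boundedly many times.
\end{proof}

We can now conclude the main result.

\begin{theorem}\label{thm_main}
For every $d$ there are constants $C_d$, $\kappa_d$ and $\theta_d<\pi$ with the following property. Every family of polytopes in $\R^d$ with $n\ge2$ vertices in total has an ordered triangulation with at most $n^{C_d}$ simplices and $\kappa\le\kappa_d$. All dihedral angles of all its simplices of dimension at least two are at most $\theta_d$.
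\end{theorem}
\begin{proof}
By Lemma \ref{lem_step}, $(\mathrm S_d)$ holds. Apply it with $N=Cn$, letting $\cD$ consist of the vertex coordinates and $1,\dots,N$. The triangulation is tame, so it has at most $N^C$ simplices. By (G3) we may take $\theta_d=\pi-\arcsin(1/\kappa_d)$.
\end{proof}

\begin{remark}
One may add a bounding box to the family, so the triangulation extends to the surrounding space. By Lemma \ref{lem_constr}(a), any mesh size $h$ is reached with $O(n^{C_d}(1+h^{-1}\diam X)^d)$ simplices and the same $\theta_d$. No bound in terms of $n$ can hold with $\theta_d<\pi/2$ \cite{BCER,Bishop}. Also $C_3\ge2$, even without an angle condition \cite{Chazelle}.
\end{remark}

\section{Application I: polyhedral meshes of bounded local complexity}

For a mesh with many elements, one wants the cost to be linear in their number. Let $\cP$ be a family with $X=|\cP|$, and let $n\ge2$. Our only assumption concerns sizes and numbers.
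\begin{itemize}
\item[(\textbf{A1})] There is a $1$-Lipschitz function $h:\R^d\to(0,\infty)$ such that, for each $x\in X$, the members containing $x$ have diameter at most $h(x)$, and the members meeting $B(x,h(x))$ have at most $n$ vertices in total.
\end{itemize}
For example, (A1) holds with bounded $n$ if each cell of a Cartesian or quasi-uniform simplicial mesh is cut by boundedly many arbitrary planes. In the quasi-uniform case, it holds for all three classes of meshes in \cite{Guo}. The function $h$ also allows grading.

\begin{theorem}\label{thm_local}
Under Assumption (A1), $\cP$ has an ordered triangulation with $\kappa\lesssim1$ such that at most $n^C$ simplices meet any ball $B(x,h(x)/2)$ with $x\in X$. In particular, each member of $\cP$ is divided into at most $n^C$ simplices, and the angle bound depends only on $d$.
\end{theorem}
\begin{proof}
Put $r_a=h(a)/(100d)$, and choose a maximal set of centers in $X$ with $|a-b|\ge\max\{r_a,r_b\}/2$. Define $B_b^*$, $K_b$ and the colors as in Section \ref{sec:assembly}, with no rims and with $E_b=\emptyset$.

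Call a family or triangulation \textit{sparse} if each member lies in some $K_b$ and each $B_b^*$ contains at most $n^C$ of its vertices. By (A1), the family $\cQ_0$ of all $P\cap K_b$ is sparse.

We repeat Step 5 of Lemma \ref{lem_step}. At the center $b$, we apply Lemma \ref{lem_cut} only to the members of $\cQ_{j-1}$ that meet $B(b,3r_b)$. By \eqref{inside}, they have at most $n^C$ vertices. So we may use a separate data set for each $b$, containing their coordinates and those of $b$ and $r_b$, with a common $N=n^C$. The other members are fixed by $\Phi_s$. Hence the combined cut satisfies (H1)--(H4), except that $\tau$ need not be tame over a single data set. Each center creates at most $n^C$ vertices, all in $B_b^*$. So $\cQ_j$ and $\cQ^b$ are sparse.

By Theorem \ref{thm_main}, each $\cQ^b$ has a triangulation with $\kappa\lesssim1$ and at most $n^C$ simplices. We glue in the reverse order of the colors. In the proof of Theorem \ref{thm_glue}, we now obtain $\cT'$ from Theorem \ref{thm_main}, separately on each surface $\{g^b=0\}$. The only other use of tameness there was to show that the output is tame. Instead, we check that it is sparse. Lemma \ref{lem_constr}(a) divides each simplex into at most $n^C$ pieces. The layer at $b$ adds at most $n^C$ vertices, and $\Psi$ moves points only within the balls $B(b,3r_b)$.

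After $J\lesssim1$ rounds we have a sparse triangulation of $\cQ_0$, and hence of $\cP$, with $\kappa\lesssim1$. A ball $B(x,h(x)/2)$ meets boundedly many cubes $K_b$, and each member of $\cP$ is covered by boundedly many such balls. This gives both counts.
\end{proof}

\section{Application II: error estimates with discontinuous coefficients}\label{sec:fem}

Let $\Omega\subset\R^3$ be a Lipschitz polyhedron with a polyhedral mesh $\cT_h$. Write its elements as unions of polytopes, and assume that these satisfy (A1) with a constant function $h$. Let $\Omega$ be partitioned into subdomains $\Omega_i$ that are unions of elements. As in \cite{Guo}, we seek $u\in H_0^1(\Omega)$ with
\[
(\beta\nabla u,\nabla v)_\Omega=(f,v)_\Omega\qquad\forall v\in H_0^1(\Omega),
\]
where $0<\beta_0\le\beta\le\beta_1$ and $\beta$ may jump between subdomains.

Let $V_h\subset H_0^1(\Omega)$ be the Lagrange space of degree $p$ on the triangulation of Theorem \ref{thm_local}, and let $u_h\in V_h$ be the Galerkin solution. Below, the hidden constants depend only on $p$ and $\beta_1/\beta_0$.

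\begin{theorem}\label{thm_fem}
There holds $\dim V_h\lesssim n^C\,\#\cT_h$. If $p\ge2$ and $u|_{\Omega_i}\in H^{p+1}(\Omega_i)$ for all $i$, then
\begin{equation}\label{fem1}
|u-u_h|_{1,\Omega}^2\lesssim h^{2p}\sum_i|u|_{p+1,\Omega_i}^2 .
\end{equation}
If $p=1$ and each $u|_{\Omega_i}$ has an extension $u_i\in H^2(\R^3)$, then
\begin{equation}\label{fem2}
|u-u_h|_{1,\Omega}^2\lesssim n^Ch^2\sum_i|u_i|_{2,\R^3}^2 .
\end{equation}
\end{theorem}
\begin{proof}
Each element has diameter at most the mesh size $h$, so the dimension bound follows from Theorem \ref{thm_local}. In both cases $u$ is continuous. By C\'ea's lemma, it suffices to estimate the error of the Lagrange interpolant $I_pu$.

For a tetrahedron $\sigma$, let $\vartheta_\sigma$ be the largest angle between a direction and its nearest edge direction. Jamet's theorem \cite{Jamet}, see also \cite{Rand}, states for $p>3/2$ that
\[
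|u-I_pu|_{1,\sigma}\lesssim(\diam\sigma)^p\,|u|_{p+1,\sigma}/\cos\vartheta_\sigma .
\]
By \eqref{jamet}, $\cos\vartheta_\sigma\gtrsim1$. This proves \eqref{fem1}.

For $p=1$, let $\sigma\subset\overline\Omega_i$, and let $B\supset\sigma$ be a closed ball of radius $h$. By the Poincar\'e and Morrey inequalities, there is an affine function $q$ such that $w=u_i-q$ satisfies
\[
|w|_{1,B}\lesssim h|u_i|_{2,B},\qquad|w(x)-w(y)|\lesssim|x-y|^{1/2}|u_i|_{2,B}\quad\forall x,y\in B.
\]
Let $\ell$ be the length of the shortest edge of $\sigma$. By (G2), $|\nabla Iw|\lesssim\ell^{-1/2}|u_i|_{2,B}$. Since $|\sigma|\le\ell h^2$, we get $|u-Iu|_{1,\sigma}=|w-Iw|_{1,\sigma}\lesssim h|u_i|_{2,B}$. By Theorem \ref{thm_local}, each point lies in at most $n^C$ of the balls $B$. Summing over $\sigma$ gives \eqref{fem2}.
\end{proof}

\begin{remark}
If the dual problem has the piecewise $H^2$ regularity used in \eqref{fem2}, the usual duality argument gains one power of $h$ in $L^2$. Eliminating the unknowns inside each polyhedron gives a method in the format of \cite{Guo}: the trace space lives on a face triangulation, and the lifting is the discrete $\beta$-harmonic extension. Unlike in \cite{Guo}, vertices are added to the faces. In return, no inscribed ball, path condition or special form of the elements is needed.
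\end{remark}

\appendix
\section{Proof of Lemma \ref{lem_constr}}\label{app:constr}

Let $\sigma\in\cT$ have vertices $v_0<\dots<v_j$ and path edges $e_i$. By (G1), it suffices to bound $\kappa$ for the simplices of top dimension in or over $\sigma$.

(a) Write the points of $\sigma$ as $v_0+\sum s_ie_i$ with $1\ge s_1\ge\dots\ge s_j\ge0$. Cut along $ms_i\in\mathbb Z$ and $m(s_i-s_l)\in\mathbb Z$. This is Freudenthal's edgewise subdivision, which is compatible across faces \cite{EG}. Each piece is spanned by a path whose edges are the vectors $e_i/m$ in some order. Order the new vertices by the interpolant of the rank of the old ones, breaking ties arbitrarily. This function increases along each $e_i$, so the above edges are the path edges. Both bounds follow.

(b) Order the vertices $(v,w(v))$ lexicographically. Let $w^-\le w^+$ be consecutive distinct functions over $\sigma$, and put $v_i^\pm=(v_i,w^\pm(v_i))$. Raise the nodal values from $w^-$ to $w^+$ one at a time, starting at $v_j$. The successive graphs bound the simplices
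\begin{equation}\label{stair}
[v_0^-,\dots,v_i^-,v_i^+,\dots,v_j^+],\qquad v_i^-\ne v_i^+ .
\end{equation}
These triangulate the region between the two graphs, and the construction restricts to the same one over each face of $\sigma$. If all the functions agree on $\sigma$, we just take their graph.

The path edges of \eqref{stair} are lifts of the $e_l$, with slope at most $s$, and one vertical edge. Expand a vector $\xi$ in these edges, with coefficients $a_l$ for the lifts. Horizontal projection gives $\sum|a_l||e_l|\le\kappa(\sigma)|\xi|$. So in \eqref{kappa} the lifts contribute at most $(1+s)\kappa(\sigma)|\xi|$, and the vertical edge at most $(1+s\kappa(\sigma))|\xi|$.

(c) Take \eqref{stair} with $w^-=0$ and $w^+=L$. Each simplex is the join of its bottom and top faces. Subdividing the top faces by $\cT'$ therefore subdivides the complex. The new simplices are joins of $[v_0,\dots,v_i]$ with simplices $\sigma'\subset[v_i,\dots,v_j]$ of $\cT'$. Their path edges are $e_1,\dots,e_i$, an edge $b$ of height $L$ and length $O(L)$, and the path edges of $\sigma'$.

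Let $\xi=\sum_{l\le i}a_le_l+\alpha b+\xi'$ with $\xi'$ parallel to $\sigma'$. The last coordinate gives $|\alpha||b|\lesssim|\xi|$. Since $\xi'$ is a combination of $e_{i+1},\dots,e_j$, we get $\sum_{l\le i}|a_l||e_l|+|\xi'|\lesssim\kappa(\sigma)|\xi|$. Expanding $\xi'$ in the path edges of $\sigma'$ costs a further factor $\kappa(\sigma')$.

\section{Proof of Lemma \ref{lem_straight}}\label{app:straight}

We add to $\cP$ all intersections of its members. These are again images of subcomplexes, and the family remains closed under taking faces. Put
\[
G_\mu=\big((1-\mu)\Psi+\mu I\Psi\big)\circ\Psi^{-1},\qquad G=G_1 .
\]
By convexity, $G_\mu$ maps each member of $\cP$ into itself.

Fix a member $P$ of dimension $j\ge1$, and work in its affine hull. The homotopy $G_\mu$ starts at the identity and keeps $\partial P$ in $\partial P$. So $G|_P$ has degree one at each interior point of $P$. On the image under $\Psi$ of an open $j$-simplex, all the maps $G_\mu$ are injective. Hence $G$ is open there and has local degree $+1$.

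The map $G$ is finite-to-one. So each interior point $x$ of $P$ has a small neighborhood $U$ whose closure contains no other preimage of $G(x)$. Arbitrarily near $G(x)$ there are points of $G(U)$ that avoid the images of all simplices of dimension less than $j$. Counting their preimages in $U$ shows that the local degree of $G$ at $x$ is at least one. In particular, $G(U)$ contains a neighborhood of $G(x)$, so $G(x)$ is interior to $P$.

The local degrees over an interior point sum to one. Thus $G$ maps the relative interior of $P$ bijectively onto itself. Applying this to all faces, we see that $G$ is a bijection of each member onto itself.

Finally, suppose $G(x)=G(x')$ with $x\in P$ and $x'\in P'$. This point lies in $P\cap P'$, so it has a preimage $x''\in P\cap P'$. Then $x=x''=x'$. Hence $I\Psi$ is a bijection onto $|\cP|$ that is affine on simplices and maps $\Psi^{-1}(P)$ onto $P$, as claimed.

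\begin{thebibliography}{99}
\bibitem{ACP} G. Alberti, M. Cs\"ornyei, and D. Preiss, \textit{Differentiability of Lipschitz functions, structure of null sets, and other problems}, in Proc. ICM 2010, Vol. III, pp. 1379--1394.
\bibitem{BA} I. Babu\v{s}ka and A. K. Aziz, \textit{On the angle condition in the finite element method}, SIAM J. Numer. Anal., 13 (1976), pp. 214--226.
\bibitem{BGH} J. Basch, L. J. Guibas, and J. Hershberger, \textit{Data structures for mobile data}, J. Algorithms, 31 (1999), pp. 1--28.
\bibitem{VEM} L. Beir\~ao da Veiga, F. Brezzi, A. Cangiani, G. Manzini, L. D. Marini, and A. Russo, \textit{Basic principles of virtual element methods}, Math. Models Methods Appl. Sci., 23 (2013), pp. 199--214.
\bibitem{BCER} M. Bern, P. Chew, D. Eppstein, and J. Ruppert, \textit{Dihedral bounds for mesh generation in high dimensions}, in Proc. SODA, 1995, pp. 189--196.
\bibitem{BDE} M. Bern, D. Dobkin, and D. Eppstein, \textit{Triangulating polygons without large angles}, Internat. J. Comput. Geom. Appl., 5 (1995), pp. 171--192.
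\bibitem{BE} M. Bern and D. Eppstein, \textit{Mesh generation and optimal triangulation}, in Computing in Euclidean Geometry, World Scientific, 1992, pp. 23--90.
\bibitem{BEG} M. Bern, D. Eppstein, and J. Gilbert, \textit{Provably good mesh generation}, J. Comput. System Sci., 48 (1994), pp. 384--409.
\bibitem{BMR} M. Bern, S. Mitchell, and J. Ruppert, \textit{Linear-size nonobtuse triangulation of polygons}, Discrete Comput. Geom., 14 (1995), pp. 411--428.
\bibitem{Bishop} C. J. Bishop, \textit{Nonobtuse triangulations of PSLGs}, Discrete Comput. Geom., 56 (2016), pp. 43--92.
\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \textit{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BS} S. C. Brenner and L.-Y. Sung, \textit{Virtual element methods on meshes with small edges or faces}, Math. Models Methods Appl. Sci., 28 (2018), pp. 1291--1336.
\bibitem{CC} S. Cao and L. Chen, \textit{Anisotropic error estimates of the linear nonconforming virtual element methods}, SIAM J. Numer. Anal., 57 (2019), pp. 1058--1081.
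\bibitem{Chazelle} B. Chazelle, \textit{Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm}, SIAM J. Comput., 13 (1984), pp. 488--507.
\bibitem{CWW} L. Chen, H. Wei, and M. Wen, \textit{An interface-fitted mesh generator and virtual element methods for elliptic interface problems}, J. Comput. Phys., 334 (2017), pp. 327--348.
\bibitem{DRS} J. A. De Loera, J. Rambau, and F. Santos, \textit{Triangulations: Structures for Algorithms and Applications}, Springer, 2010.
\bibitem{EG} H. Edelsbrunner and D. R. Grayson, \textit{Edgewise subdivision of a simplex}, Discrete Comput. Geom., 24 (2000), pp. 707--719.
\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, \textit{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets, North-Holland, 1975, pp. 609--627.
\bibitem{Guo} R. Guo, \textit{On the maximum angle conditions for polyhedra with virtual element methods}, arXiv:2212.07241.
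\bibitem{Guo2} R. Guo, \textit{Virtual element methods based on boundary triangulation: fitted and unfitted meshes}, arXiv:2501.04021.
\bibitem{Jamet} P. Jamet, \textit{Estimations d'erreur pour des \'el\'ements finis droits presque d\'eg\'en\'er\'es}, RAIRO Anal. Num\'er., 10 (1976), pp. 43--60.
\bibitem{KKV} A. Khademi, S. Korotov, and J. E. Vatne, \textit{On generalizations of the Synge--K\v{r}\'{\i}\v{z}ek maximum angle condition for $d$-simplices}, arXiv:1811.12906.
\bibitem{Krizek} M. K\v{r}\'{\i}\v{z}ek, \textit{On the maximum angle condition for linear tetrahedral elements}, SIAM J. Numer. Anal., 29 (1992), pp. 513--520.
\bibitem{Mitchell} S. A. Mitchell, \textit{Refining a triangulation of a planar straight-line graph to eliminate large angles}, in Proc. FOCS, 1993, pp. 583--591.
\bibitem{MV} S. A. Mitchell and S. A. Vavasis, \textit{Quality mesh generation in higher dimensions}, SIAM J. Comput., 29 (2000), pp. 1334--1370.
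\bibitem{Mostowski} T. Mostowski, \textit{Lipschitz equisingularity}, Dissertationes Math., 243 (1985).
\bibitem{Rand} A. Rand, \textit{Average interpolation under the maximum angle condition}, SIAM J. Numer. Anal., 50 (2012), pp. 2538--2559.
\bibitem{Tan} T.-S. Tan, \textit{An optimal bound for high-quality conforming triangulations}, Discrete Comput. Geom., 15 (1996), pp. 169--193.
\bibitem{Thurston} W. Thurston, \textit{The theory of foliations of codimension greater than one}, Comment. Math. Helv., 49 (1974), pp. 214--231.
\bibitem{Valette} G. Valette, \textit{Regular vectors and bi-Lipschitz trivial stratifications in o-minimal structures}, arXiv:2110.05759.
\bibitem{Whitehead} J. H. C. Whitehead, \textit{On $C^1$-complexes}, Ann. of Math., 41 (1940), pp. 809--824.
\end{thebibliography}
\end{document}
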